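\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\nm}[1]{\Vert #1\Vert}
\newcommand{\tn}[1]{\vert\!\vert\!\vert #1\vert\!\vert\!\vert}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\Os}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\curl}{curl}

\title{Maximum-norm stability of discrete de Rham complexes\\ on non-convex polytopal domains}
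\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Galerkin projection of a closed or exact differential form is stable in the maximum norm, uniformly in the mesh size and without logarithmic factors. In dimensions two and three this holds for all form degrees on every Lipschitz polytope, with no condition on convexity or topology. In higher dimension $n$ it holds for $1$-forms and $(n-1)$-forms on every Lipschitz polytope, and for all degrees on convex ones. The result covers the simplicial finite element complexes and the polytopal Discrete de Rham complex, of any polynomial degree, on quasi-uniform meshes. It gives maximum-norm best approximation for Lagrange, N\'ed\'elec and Raviart--Thomas elements, optimal pointwise convergence rates for the Discrete de Rham method, and the weak discrete maximum principle on non-convex polytopes in every dimension $n\ge3$. A key step is an $L^1$-type estimate for continuous potentials of localised data, which survives the singularities at re-entrant edges and corners.
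\end{abstract}

\section{Introduction}

Compatible discretisations of the Poisson, Darcy and Maxwell equations all split a form into a closed part and a part orthogonal to the kernel of the exterior derivative. Uniform discrete Poincar\'e inequalities control this splitting in $L^2$. They give no uniform information on point values, which are needed to handle nonlinear constitutive laws and pointwise constraints. This paper asks whether the discrete splitting is also stable in the maximum norm.

For Lagrange elements the question is classical. The Ritz projection is stable in $W^{1,\infty}$ on convex polygons \cite{RS} and on convex polyhedra \cite{GLRS}; see \cite{DLSW} for graded meshes and \cite{DRS} for a bound by the maximal function. These proofs rely on regularity that makes gradients of solutions H\"older continuous, and this fails at a re-entrant edge. On non-convex polygons, Schatz \cite{Sch80} proved a weak discrete maximum principle and $L^\infty$-stability. With an inverse inequality his result also bounds the gradient, up to a logarithm for linear elements. Leykekhman and Li \cite{LL} extended the weak maximum principle to convex polyhedra. To our knowledge, both this principle and $W^{1,\infty}$-stability have remained open on non-convex polyhedra. Maximum-norm estimates for mixed methods are known under strong elliptic regularity assumptions \cite{Dur,GN}. We know of no comparable stability theorem for edge elements on general polyhedra.

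On polytopal meshes, Di Pietro, Droniou, Hanot and Pitassi \cite{DDHP} proved uniform $L^2$ Poincar\'e inequalities on domains of general topology for the Discrete de Rham (DDR) complex of differential forms of \cite{BDDH}. A conforming lifting and adjoint consistency followed in \cite{DDP}, and Sobolev inequalities for the three-dimensional complex in \cite{DDHP2}. We are not aware of a maximum-norm theory for this complex, even on convex domains.

The aim of the present work is to provide this theory for both families of methods, on the domains for which the $L^2$ theory is available. Let $\Pi$ be the $L^2$-orthogonal projection on closed or on exact forms, and let $\Pi_h$ be its discrete counterpart. Theorem~\ref{thm:main} shows that
\[
\nm{\Pi_hg}_{L^p}\lesssim\nm{g}_{L^p}+\nm{\Pi g}_{L^p},\qquad 2\le p\le\infty,
\]
together with a localised pointwise version. In three dimensions this holds on every Lipschitz polyhedron, although $\Pi$ itself may be unbounded in $L^p$ for all large $p$. Corollaries~\ref{cor:error} and~\ref{cor:poincare} give error estimates and a maximum-norm counterpart of the Poincar\'e inequality on orthogonal complements. Theorem~\ref{thm:wmp} is the weak maximum principle.

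The usual proofs estimate the error of a discrete Green function in $L^1$. We use no discrete Green function. Instead, we test the scheme with a cut-off of its own solution at a scale $H=Mh$, and compare this test function with the continuous potential that has the same derivative. Because of the singularities, the $L^1$-norm of this potential on an annulus of radius $R$ may grow like $(R/H)^\beta$, but only with $\beta<1$. Its approximation in $L^1$ gains a factor $(H/R)^{2s}$ for any $s<\frac12$. The contributions of the annuli are therefore summable, and their sum is small when $M$ is large. Several ingredients are borrowed: cut-offs and superapproximation from \cite{NS}, dyadic decompositions and weighted pointwise bounds from \cite{SW,Sch98}, and the comparison with a continuous potential from the theory of discrete compactness \cite{Hip}.

The paper is structured as follows. Section~\ref{sec:main} describes the discrete complexes and states the main results. Section~\ref{sec:pot} establishes the estimate for continuous potentials. The stability theorem is proved in Section~\ref{sec:proof} and the weak maximum principle in Section~\ref{sec:wmp}. Appendix~\ref{app:ddr} places the DDR complex in our setting, and Appendix~\ref{app:qi} constructs a commuting quasi-interpolator.

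\section{Main results}\label{sec:main}

\subsection{Setting}

\subsubsection{Polytopal mesh}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded connected open polytope whose boundary is locally the graph of a Lipschitz function. We consider polytopal meshes that are regular in the sense of \cite[Section~2.1]{DDHP}. Their cells are flat, homeomorphic to balls, and star-shaped with respect to balls of comparable size. There is a shape-regular simplicial submesh $\mathcal S_h$ with a bounded number of simplices in each cell. We also assume \emph{quasi-uniformity}: all cells and simplices of positive dimension have diameter at most $h$ and comparable to $h$. The $n$-cells $T$ are called elements, and $x_T$ is a star centre of $T$.

The notation $a\lesssim b$ means $a\le Cb$. The constant $C$ may depend on $\Omega$, the mesh regularity and quasi-uniformity, the polynomial degree, the constants in Assumption~\ref{ass}, and fixed exponents. It does not depend on $h$ or on the data. We write $a\simeq b$ when $a\lesssim b\lesssim a$. The product and norm of $L^2(D\cap\Omega)$ are $(\cdot,\cdot)_D$ and $\nm{\cdot}_D$, and the index is dropped when $D=\Omega$.

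\subsubsection{Differential forms}

Let $V^k=H\Lambda^k(\Omega)$ for all $k$ (natural boundary conditions), or $V^k=\mathring H\Lambda^k(\Omega)$ for all $k$ (essential boundary conditions). Let $\D^*$ be the Hilbert space adjoint of $\D$, and let $Y^k$ be the intersection of $V^k$ with the domain of $\D^*$. The gradient $\nabla$ acts on the components of a form.

We fix $k\in\{1,\dots,n-1\}$ and let $Z$ be either $\Ker\D\subset V^k$ or $\D V^{k-1}$. Both are closed in $L^2\Lambda^k(\Omega)$, and $\Pi$ denotes the orthogonal projection on $Z$. Our only geometric hypothesis is
\begin{equation}\label{eq:H}
k\in\{1,n-1\}\quad\text{or}\quad\Omega\text{ is convex}.
\end{equation}
It always holds when $n\le3$.

\subsection{Discrete complexes}

Let $\Co^k(T)$ be the space of $k$-forms that are continuous on each closed simplex of $\mathcal S_h$ in $T$ and have single-valued traces on all subsimplices. Define $\Co^k(\Omega)$ in the same way, with zero traces on $\partial\Omega$ in the essential case.

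\begin{assumption}[Discrete complex]\label{ass}
Fix $r\ge0$. For each form degree $k$ and element $T$, the space $X^k(T)\subset\Co^k(T)$ consists of piecewise polynomial forms of bounded degree and contains $\Po_r\Lambda^k(T)$. The space $X_h^k$ consists of the forms in $\Co^k(\Omega)$ whose restrictions lie in the $X^k(T)$. Moreover:
\begin{enumerate}[label=(A\arabic*)]
\item There are projections $I_T:\Co^k(T)\to X^k(T)$, uniformly bounded in $L^\infty(T)$, that commute with $\D$ on piecewise $C^1$ forms and patch together into $I_h:\Co^k(\Omega)\to X^k_h$. The form $I_Tu$ depends linearly on finitely many moments $\int_f\tr_fu\wedge\mu$, where $f\subset T$ is a cell and $\mu$ is polynomial.
\item The discrete inner product is $(\cdot,\cdot)_h=\sum_T(\cdot,\cdot)_{h,T}$, where
\[
(v,v)_{h,T}\simeq\nm v_T^2,\qquad (a,v)_{h,T}=(a,v)_T\qquad\forall v\in X^k(T),\ \forall a\in\Po_r\Lambda^k(T).
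\]
\end{enumerate}
\end{assumption}

We set $Z_h=X_h^k\cap\Ker\D$ or $Z_h=\D X_h^{k-1}$, according to the choice of $Z$. Thus $Z_h\subset Z$.

For $v\in X_h^k$, let $q_v|_T\in X^k(T)$ represent the functional $z\mapsto(v,z)_{h,T}-(v,z)_T$ in $L^2(T)$. By (A2), $q_v$ has zero mean on each element and
\begin{equation}\label{eq:qv}
(v,z)_h=(v+q_v,z)\quad\forall z\in X_h^k,\qquad \nm{q_v}_T\lesssim\min_{a\in\Po_r\Lambda^k(T)}\nm{v-a}_T.
\end{equation}

\subsubsection{Finite element complexes}

On a simplicial mesh, the complexes built from the spaces $\Po_m^-\Lambda^k$ and $\Po_m\Lambda^k$ of \cite{AFW} satisfy Assumption~\ref{ass}, with the canonical interpolators and the $L^2$-product. In this case $\Pi_h$ denotes the $L^2$-orthogonal projection on $Z_h$.

\subsubsection{The Discrete de Rham complex}

Consider the DDR complex of degree $r$, with interpolator $\ul I$ and potential reconstructions $P_T$; see \cite{BDDH} and \cite[Section~2.3]{DDHP}. In the essential case the components on $\partial\Omega$ are zero. The local products are $(P_T\ul\omega,P_T\ul\mu)_T+s_T(\ul\omega,\ul\mu)$. As usual, the symmetric stabilisation $s_T$ vanishes when one argument interpolates a form in $\Po_r\Lambda^k(T)$, and it makes the induced norm uniformly equivalent to the component norm $\tn{\cdot}_T$. Let $\pi_r$ be the elementwise $L^2$-projection on $\Po_r\Lambda^k$.

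\begin{lemma}[Conforming realisation]\label{lem:ddr}
There is an injective cochain map $L$ on the DDR complex whose image satisfies Assumption~\ref{ass}, with $I_h=L\ul I$ and the transported inner product. Moreover, $\nm{L\ul\omega}_T\simeq\tn{\ul\omega}_T$ and $\pi_rL\ul\omega=P_T\ul\omega$ on each element $T$.
\end{lemma}
\begin{proof}See Appendix~\ref{app:ddr}.\end{proof}

We identify $\ul\omega$ with $L\ul\omega$. A maximum-norm bound on $L\ul\omega$ then bounds the potential reconstruction and every component of $\ul\omega$. For DDR, we define $\Pi_hg\in Z_h$ by
\begin{equation}\label{eq:ddr.scheme}
(\Pi_hg,z)_h=(g,\pi_rz)=(\pi_rg,z)\qquad\forall z\in Z_h.
\end{equation}
This problem can be assembled without $L$. When $Z=\D V^{k-1}$, we have $\Pi_hg=\D u_h$, where $u_h$ solves the DDR scheme for $\D^*\D u=\D^*g$.

\subsubsection{Quasi-interpolation}

\begin{lemma}[Commuting quasi-interpolator]\label{lem:qi}
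There are $1\le c_1\lesssim1$ and, in each degree, linear maps $J_h:L^2\Lambda^k(\Omega)\to X_h^k$ and $K_h:\Co^k(\Omega)\to X_h^{k-1}$ with the following properties, where $B_T:=B(x_T,c_1h)$.
\begin{enumerate}[label=(\roman*)]
\item $\D J_hu=J_h\D u$ for $u\in V^k$. In particular, $J_hZ\subset Z_h$.
\item $\nm{J_hu}_T\lesssim\nm u_{B_T}$. If $B_T\subset\Omega$, then $\nm{J_hu-a}_T\lesssim\nm{u-a}_{B_T}+h\nm a_{B_T}$ for every constant form $a$.
\item $\nm{K_hu}_{L^\infty(T)}\lesssim h\nm u_{L^\infty(B_T\cap\Omega)}$ and, for piecewise $C^1$ forms $u\in\Co^k(\Omega)$,
\begin{equation}\label{eq:homotopy}
I_hu=J_hu+\D K_hu+K_h\D u.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}See Appendix~\ref{app:qi}.\end{proof}

\subsection{Maximum-norm stability}

For a square-integrable $f$ and $x\in\Omega$, set $f^\sharp(x):=h^{-n/2}\nm f_{B(x,h)}$. By Jensen's inequality, $\nm{f^\sharp}_{L^p}\lesssim\nm f_{L^p}$ for $p\ge2$.

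\begin{theorem}[Stability of the discrete Hodge projection]\label{thm:main}
Let \eqref{eq:H} and Assumption~\ref{ass} hold. There is $\gamma\in(0,1)$, depending only on $\Omega$, with the following property. Let $g,q\in L^2\Lambda^k(\Omega)$, with $q$ of zero mean on each element, and let $w_h\in Z_h$ solve
\begin{equation}\label{eq:problem}
(w_h,z)_h=(g+q,z)\qquad\forall z\in Z_h.
\end{equation}
Set $G:=g^\sharp+(\Pi g)^\sharp+q^\sharp$. Then
\begin{align}
|w_h(x)|&\lesssim\sup_{y\in\Omega}\Big(\frac{h}{h+|x-y|}\Big)^{\gamma}G(y)&&\text{for a.e. }x\in\Omega,\label{eq:pointwise}\\
\nm{w_h}_{L^p}&\lesssim\nm G_{L^p}&&\text{for }2\le p\le\infty.\label{eq:Lp}
\end{align}
In particular, for finite elements $(q=0)$ and for DDR $(q=\pi_rg-g)$,
\[
\nm{\Pi_hg}_{L^p}\lesssim\nm g_{L^p}+\nm{\Pi g}_{L^p},
\qquad\text{and}\qquad
\nm{\Pi_hg}_{L^\infty}\lesssim\nm g_{L^\infty}\ \text{ if }g\in Z.
\]
\end{theorem}
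\begin{proof}See Section~\ref{sec:proof}.\end{proof}

\begin{corollary}[Error estimates]\label{cor:error}
Assume \eqref{eq:H}, let $g\in L^2\Lambda^k(\Omega)$, and set $u:=\Pi g$.
\begin{enumerate}[label=(\roman*)]
\item For finite elements and $2\le p\le\infty$, we have $\nm{u-\Pi_hg}_{L^p}\lesssim\inf_{z\in Z_h}\nm{u-z}_{L^p}$.
\item For DDR, if $g$ and $u$ belong to $C^{r+1}(\overline\Omega)$, then
\[
\nm{u-\Pi_hg}_{L^\infty}+\nm{u-\pi_r\Pi_hg}_{L^\infty}\lesssim h^{r+1}\big(\nm g_{C^{r+1}}+\nm u_{C^{r+1}}\big).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(i) For $z\in Z_h$ we have $u-\Pi_hg=(\Id-\Pi_h)(u-z)$ and $u-z\in Z$. Theorem~\ref{thm:main} applies.

(ii) By \eqref{eq:homotopy}, $v:=I_hu=J_hu+\D K_hu$ belongs to $Z_h$. For $z\in Z_h$, equations \eqref{eq:ddr.scheme} and \eqref{eq:qv} and the identity $(g,z)=(u,z)$ give
\[
(\Pi_hg-v,z)_h=\big((u-v)+(\pi_rg-g-q_v),z\big).
\]
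Here $u-v\in Z$, and $\pi_rg-g-q_v$ has zero element means. Both are $O(h^{r+1})$ in $L^\infty$, by Taylor's formula, (A1) and \eqref{eq:qv}. Theorem~\ref{thm:main} bounds $\Pi_hg-v$. The triangle inequality and the $L^\infty$-boundedness of $\pi_r$ conclude the proof.
\end{proof}

The next result passes every $L^p$ Poincar\'e inequality on the continuous orthogonal complement to the discrete one, including the endpoint $p=\infty$.

\begin{corollary}[Potentials in the orthogonal complement]\label{cor:poincare}
Assume \eqref{eq:H} and take $Z=\Ker\D$. Let $\omega_h\in X_h^k$ be orthogonal to $Z_h$ for $(\cdot,\cdot)_h$, and let $\omega\in V^k\cap Z^\perp$ satisfy $\D\omega=\D\omega_h$. Then, for $2\le p\le\infty$,
\[
\nm{\omega_h}_{L^p}\lesssim\nm\omega_{L^p}+h\nm{\D\omega}_{L^p}.
\]
For finite elements we also have $\nm{\omega-\omega_h}_{L^p}\lesssim\inf\{\nm{\omega-v}_{L^p}:v\in X_h^k,\ \D v=\D\omega\}$.
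\end{corollary}

\begin{proof}
We have $\omega=(\Id-\Pi)\omega_h$. Set $v:=J_h\omega+K_h\D\omega_h$. By Lemma~\ref{lem:qi} and inverse inequalities, $\nm v_{L^p}\lesssim\nm\omega_{L^p}+h\nm{\D\omega}_{L^p}$. By \eqref{eq:homotopy}, $w_h:=\omega_h-v=J_h\Pi\omega_h+\D K_h\omega_h$ belongs to $Z_h$. For $z\in Z_h$,
\[
(w_h,z)_h=-(v,z)_h=\big((\omega-v)-q_v,z\big).
\]
Since $\omega-v\in Z$, Theorem~\ref{thm:main} gives the first bound. The second follows from the identity $\omega-\omega_h=(\Id-\Pi_h)(\omega-v)$, valid for every $v$ in the infimum.
\end{proof}

\begin{remark}[Three dimensions]
On any Lipschitz polyhedron, Corollary~\ref{cor:error}(i) shows that the Lagrange solution $u_h$ of the Poisson problem and the N\'ed\'elec solution $A_h$ of the magnetostatic problem satisfy
\[
\nm{\nabla(u-u_h)}_{L^\infty}\lesssim\inf_{v_h}\nm{\nabla(u-v_h)}_{L^\infty},\qquad
\nm{\curl(A-A_h)}_{L^\infty}\lesssim\inf_{v_h}\nm{\curl(A-v_h)}_{L^\infty}.
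\]
Corollary~\ref{cor:poincare} with $k=2$ is the corresponding statement for the Raviart--Thomas flux with a discrete source.
\end{remark}

Gradients are generally unbounded on non-convex domains, whereas solutions are bounded. The pointwise estimate \eqref{eq:pointwise} also gives information at the level of the solution.

\begin{theorem}[Weak discrete maximum principle]\label{thm:wmp}
Let $n\ge3$ and let $\Omega$ be any Lipschitz polytope. Let $U_h$ be the Lagrange space of any fixed degree on a quasi-uniform simplicial mesh, and set $\mathring U_h:=U_h\cap H_0^1(\Omega)$.
\begin{enumerate}[label=(\roman*)]
\item If $u_h\in U_h$ satisfies $(\nabla u_h,\nabla v)=0$ for all $v\in\mathring U_h$, then $\nm{u_h}_{L^\infty(\Omega)}\lesssim\nm{u_h}_{L^\infty(\partial\Omega)}$.
\item The Ritz projection $R_h$ on $\mathring U_h$ satisfies, for all $u\in H_0^1(\Omega)\cap L^\infty(\Omega)$,
\[
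\nm{u-R_hu}_{L^\infty}\lesssim(1+|\log h|)\inf_{v\in\mathring U_h}\nm{u-v}_{L^\infty}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}See Section~\ref{sec:wmp}.\end{proof}

\begin{remark}[Scope]
We do not treat graded meshes or track the dependence on the polynomial degree. We also leave open the degrees $2\le k\le n-2$ on non-convex domains of dimension $n\ge4$. Hypothesis \eqref{eq:H} is used only in Lemma~\ref{lem:decay}, so Theorem~\ref{thm:main} holds whenever the conclusion of that lemma does.
\end{remark}

\section{An estimate for continuous potentials}\label{sec:pot}

\subsection{Setting}

Fix a triangulation of $\partial\Omega$, independent of $h$, and let $\Sigma$ be its $(n-2)$-skeleton. We call its $(n-1)$-simplices facets. Set
\[
\delta:=\dist(\cdot,\partial\Omega),\qquad\varrho:=\dist(\cdot,\Sigma)\ge\delta,\qquad\delta_R:=\min(\delta,R),\qquad\varrho_R:=\min(\varrho,R).
\]
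The sets $\partial\Omega$ and $\Sigma$ lie in finitely many affine subspaces of codimension one and two, respectively. Hence, for any ball $B\subset\R^n$ of radius $\simeq R$,
\begin{equation}\label{eq:volume}
\int_B\delta_R^{-a}\lesssim R^{n-a}\quad(0\le a<1),\qquad\int_B\varrho_R^{-a}\lesssim R^{n-a}\quad(0\le a<2).
\end{equation}

Let $c_2:=2c_1+1$. Forms in $Y^k$ are locally $H^1$ in $\Omega$. We measure their oscillation at scale $h$ by the linear expression
\[
\Os\phi:=\big(h\mathbf 1_{\{\delta>h\}}\nabla\phi,\ (h+\mathbf 1_{\{\delta\le c_2h\}})\phi\big).
\]
For each element $T$ there is a constant form $a_T$ such that
\begin{equation}\label{eq:osc}
\nm{\phi-a_T}_T+\nm{J_h\phi-a_T}_T\lesssim\nm{\Os\phi}_{B_T}.
\end{equation}
Indeed, if $B_T\subset\Omega\cap\{\delta>h\}$, take the mean of $\phi$ on $B_T$ and use Lemma~\ref{lem:qi}(ii) with the Poincar\'e--Wirtinger inequality. Otherwise $B_T\subset\{\delta\le c_2h\}$, and we take $a_T=0$.

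Let $c_2h\le H\le1$. Denote by $Q_i$ the non-empty sets among $\Omega\cap H(i+[0,1)^n)$, $i\in\mathbb Z^n$. Pick $x_i\in Q_i$ and set $Q_i^*:=\Omega\cap B(x_i,c_3H)$, where $c_3:=\sqrt n+4$. In this section the hidden constants are also independent of $H$.

\subsection{Statement of the estimate}

\begin{lemma}[Oscillation of continuous potentials]\label{lem:key}
Assume \eqref{eq:H}. There are $s\in(0,\frac12)$ and $\gamma\in(0,1)$, depending only on $\Omega$, such that the following holds. For $y\in V^k$ and $\phi:=(\Id-\Pi)y$,
\begin{equation}\label{eq:key2}
\nm{\Os\phi}\lesssim(h/H)^s\big(\nm y+H\nm{\D y}\big).
\end{equation}
If, in addition, $y$ vanishes outside $Q_j^*$, then
\begin{equation}\label{eq:key1}
\sum_i(1+|i-j|)^\gamma\nm{\Os\phi}_{Q_i}\lesssim(h/H)^s\big(\nm y+H\nm{\D y}\big).
\end{equation}
\end{lemma}
\begin{proof}See Section~\ref{sec:proof.key}.\end{proof}

The proof combines a weighted regularity estimate with a bound on the singularities of harmonic fields.

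\subsection{Weighted regularity}

\begin{lemma}[Scale-invariant weighted estimate]\label{lem:reg}
Let $0<s<\frac12$ and $0<R\lesssim1$. For all $v\in Y^k$,
\begin{equation}\label{eq:reg}
\nm{\delta_R^{-s}v}+\nm{\varrho_R^{1-s}\nabla v}\lesssim R^{-s}\big(\nm v+R\nm{\D v}+R\nm{\D^*v}\big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{(i) The first term for $R\simeq1$.} On a Lipschitz domain, $Y^k$ with its graph norm embeds continuously in $H^{1/2}(\Omega)$; see \cite{Cos} for $n=3$ and \cite[Theorem~11.2]{MMT} in general. Hardy's inequality gives $\nm{\delta^{-s}v}\lesssim\nm v_{H^s(\Omega)}$ for $s<\frac12$ \cite[Section~1.4.4]{Gri}. These two facts bound the first term.

\emph{(ii) The first term for small $R$.} By a partition of unity at scale $R$, we may assume that $v$ is supported in a ball $B(x,R)$. The boundary $\partial\Omega$ lies in $N$ hyperplanes. By linear algebra, there are $C_0\ge1$ and $r_0>0$ such that, for $t\le r_0$, the hyperplanes that meet $B(x,t)$ have a common point within distance $C_0t$ of $x$.

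Among the radii $t=(4C_0)^iR$, $0\le i\le N$, there is one for which $B(x,t)$ and $B(x,4C_0t)$ meet the same hyperplanes. We have $t\le r_0$ because $R$ is small. Let $x'$ be a common point as above, with $x'=x$ if no hyperplane is met. In $B(x',3C_0t)$ the domain coincides with a cone $x'+\Gamma$, and $v$ is supported in $B(x',2C_0t)$.

Only finitely many cones $\Gamma$ occur. For each of them, fix one ball $B(x_\Gamma,3r_\Gamma)$ in which $\Omega$ coincides with $x_\Gamma+\Gamma$. The dilation and translation that map $B(x',3C_0t)$ onto this ball have ratio $\simeq R^{-1}$, and they carry $v$ to an element of $Y^k$. Applying Step (i) to that element and scaling back gives the claim.

\emph{(iii) The second term.} For two facets $F\ne F'$, we have $\dist(x,F\cap F')\lesssim\dist(x,F)+\dist(x,F')$ if they intersect, and they are a positive distance apart otherwise. Hence there is $c\in(0,\frac14)$ such that, for $x\in\overline\Omega\setminus\Sigma$ and $B:=B(x,c\varrho_R(x))$, the doubled ball $2B$ meets at most one facet. In $2B$ the domain thus coincides with $\R^n$ or with a half-space. If $u\in Y^k$ is supported in such a ball, reflection and the Fourier transform give $u\in H^1$ and
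\begin{equation}\label{eq:gaffney}
\nm{\nabla u}^2=\nm{\D u}^2+\nm{\D^*u}^2.
\end{equation}
Applying this to a cut-off of $v$ yields
\[
\nm{\nabla v}_B\lesssim\nm{\D v}_{2B}+\nm{\D^*v}_{2B}+\varrho_R(x)^{-1}\nm v_{2B}.
\]
Multiply by $\varrho_R(x)^{1-s}$, square, and sum over a Whitney covering. Since $\delta_R\le\varrho_R\le R$, the bound on the first term concludes the proof.
\end{proof}

\subsection{Singularities of harmonic fields}

We call $w\in L^2\Lambda^k(\Omega)$ a \emph{harmonic field in a ball $B$} if $\chi w\in Y^k$ for all $\chi\in C_c^\infty(B)$, and $\D w=0$, $\D^*w=0$ in $B\cap\Omega$.

\begin{lemma}[Decay of harmonic fields]\label{lem:decay}
Assume \eqref{eq:H}. There is $\beta\in[0,1)$ such that, for $x\in\overline\Omega$, $0<t\le R\lesssim1$, and every harmonic field $w$ in $B(x,R)$,
\[
\nm w_{B(x,t)}\lesssim(t/R)^{n/2-\beta}\nm w_{B(x,R)}.
\]
\end{lemma}

\begin{proof}
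It suffices to consider small $R$ and small $t/R$.

\emph{(i) The case $k=1$.} Choose an interior ball or a Lipschitz coordinate cylinder $U$ with $B(x,cR)\subset U\subset B(x,R)$ and $c\simeq1$. On $U\cap\Omega$ we have $w=\D\vartheta$ with $\vartheta$ harmonic. On $U\cap\partial\Omega$, the function $\vartheta$ satisfies a homogeneous Neumann condition in the natural case, and is constant in the essential case.

Flatten the boundary by a bi-Lipschitz map and reflect evenly or oddly. This gives a solution of a uniformly elliptic equation in divergence form. The De Giorgi--Nash theorem \cite[Chapter~8]{GT}, together with the Caccioppoli and Poincar\'e inequalities, provides $\alpha\in(0,1]$ such that
\[
\nm{\nabla\vartheta}_{B(x,t)}\lesssim(t/R)^{n/2-1+\alpha}\nm{\nabla\vartheta}_U.
\]
We take $\beta=1-\alpha$.

\emph{(ii) The case $k=n-1$.} The Hodge star exchanges the two boundary conditions, so Step (i) applies to $\star w$.

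\emph{(iii) The convex case.} Here $Y^k\subset H^1(\Omega)$ \cite{Mit}. We first check that \eqref{eq:gaffney} holds for every $u\in Y^k$; see \cite{CD} for $n=3$. If $u$ vanishes near $\Sigma$, apply \eqref{eq:gaffney} to the forms $\chi_iu$, where $\sum_i\chi_i^2=1$ and each $\chi_i$ has small support. Both sides acquire the same extra term $\sum_i\nm{|\nabla\chi_i|u}^2$, so the identity holds for $u$. Such forms are $H^1$-dense in $Y^k$. Indeed, the truncation $u\min(1,m/|u|)$ preserves the boundary condition, and the codimension-two set $\Sigma$ has zero $H^1$-capacity.

By polarisation, $(\nabla w,\nabla v)=0$ for every $v\in Y^k$ compactly supported in $B(x,R)$. Take $v=\zeta w/\theta$, where $0\le\zeta\in C_c^\infty(B(x,R))$ and $\theta:=(|w|^2+\epsilon^2)^{1/2}$. This gives
\[
(\nabla\theta,\nabla\zeta)=-\int_\Omega\frac\zeta\theta\big(|\nabla w|^2-|\nabla\theta|^2\big)\le0.
\]
Thus $\theta$ is a subsolution of the Neumann problem. The local bound for subsolutions \cite[Chapter~8]{GT}, applied after flattening and reflection, gives $\theta\lesssim R^{-n/2}\nm\theta_{B(x,R)}$ in $B(x,R/2)\cap\Omega$. Letting $\epsilon\to0$ proves the claim with $\beta=0$.
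\end{proof}

\subsection{Proof of the estimate for continuous potentials}\label{sec:proof.key}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Since $\beta<1$, we can choose $s\in(\beta/2,\frac12)$ and then $\gamma\in(0,2s-\beta)$. Normalise $\nm y+H\nm{\D y}=1$. As $\D V^{k-1}\subset Z\subset\Ker\D$, we have
\[
\phi\in Y^k,\qquad\D\phi=\D y,\qquad\D^*\phi=0,\qquad\nm\phi\le1.
\]

\emph{(i) A pointwise bound.} For $H\le R\lesssim1$, set $F_R:=\delta_R^{-s}|\phi|+\delta_R^{1-s}|\nabla\phi|$. Each term in the definition of $\Os$ is $\lesssim h(h+\delta_R)^{s-1}F_R$. Using $(H+\delta_R)/(h+\delta_R)\le H/h$ and $2s<1$, we get
\begin{equation}\label{eq:OF}
(H+\delta_R)^s|\Os\phi|\lesssim(H/h)^s\,h\,(h+\delta_R)^{2s-1}F_R\le(hH)^sF_R.
\end{equation}
For $R=H$, Lemma~\ref{lem:reg} gives $\nm{F_H}\lesssim H^{-s}$. This proves \eqref{eq:key2}.

\emph{(ii) Decay away from the support.} Assume now that $y$ vanishes outside $Q_j^*$. Set $R_l:=2^{l+2}c_3H$, $A_0:=B(x_j,R_0)$, and $A_l:=B(x_j,R_l)\setminus B(x_j,R_{l-1})$ for $l\ge1$. Only indices with $R_l\lesssim1$ matter.

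Let $l\ge1$, and let $\psi\in L^2\Lambda^k(\Omega)$ vanish in $B:=B(x_j,R_l/4)$. The form $\Pi\psi$ is closed, and $(\Pi\psi,\D v)=(\psi,\D v)=0$ for all $v\in V^{k-1}$ supported in $B$. Hence $\Pi\psi$ is a harmonic field in $B$. Since $(y,\psi)=0$, Lemma~\ref{lem:decay} yields
\[
|(\phi,\psi)|=|(y,\Pi\psi)|\le\nm{\Pi\psi}_{Q_j^*}\lesssim2^{-l(n/2-\beta)}\nm\psi.
\]
Therefore $\nm\phi_{\Omega\setminus B}\lesssim2^{-l(n/2-\beta)}$.

Let $\eta_l$ be a smooth cut-off equal to $1$ on $A_l$, with $|\nabla\eta_l|\lesssim R_l^{-1}$, that vanishes on $B(x_j,R_l/4)$ when $l\ge1$. For $l\ge1$ we then have $\eta_l\D\phi=0$. Lemma~\ref{lem:reg} applied to $\eta_l\phi$ gives, for all $l\ge0$,
\begin{equation}\label{eq:Fl}
\nm{F_{R_l}}_{A_l}\lesssim R_l^{-s}\,2^{-l(n/2-\beta)}.
\end{equation}

\emph{(iii) Summation.} Write $R=R_l$. The function $H+\delta_R$ varies by a bounded factor on each cube of side $H$. By \eqref{eq:volume} and $2s<1$,
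\[
\sum_{i:\,Q_i\cap A_l\ne\emptyset}(H+\delta_R(x_i))^{-2s}\lesssim H^{-n}R^{n-2s}\simeq2^{ln}R^{-2s}.
\]
The Cauchy--Schwarz inequality, \eqref{eq:OF} and \eqref{eq:Fl} now give
\[
\sum_i\nm{\Os\phi}_{Q_i\cap A_l}\lesssim2^{ln/2}R^{-s}\,(hH)^s\,R^{-s}2^{-l(n/2-\beta)}\simeq(h/H)^s\,2^{-l(2s-\beta)}.
\]
If $Q_i$ meets $A_l$, then $1+|i-j|\lesssim2^l$. Since $\gamma<2s-\beta$, summing over $l$ proves \eqref{eq:key1}.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $s$ and $\gamma$ from Lemma~\ref{lem:key}. Let $H=Mh$, where $M\ge c_2$ will be fixed independently of $h$. Until then, the hidden constants do not depend on $M$. We may assume $H\le1$: once $M$ is fixed, the meshes with $h>1/M$ are covered by the bound $\nm{w_h}\lesssim\nm g+\nm q$ and inverse inequalities. Set
\[
w_j:=\nm{w_h}_{Q_j},\qquad\bar w_j:=\nm{w_h}_{Q_j^*},\qquad\bar G_j:=\nm g_{Q_j^*}+\nm{\Pi g}_{Q_j^*}+\nm q_{Q_j^*}.
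\]
Note that $\bar w_j$ is at most the sum of the $w_i$ with $|i-j|\lesssim1$.

\medskip\noindent\emph{(i) Localised test functions.}
Let $\chi_j$ be smooth, with $0\le\chi_j\le1$ and $|\nabla\chi_j|\lesssim H^{-1}$. We take it equal to $1$ on $B(x_j,(\sqrt n+1)H)$ and supported in $B(x_j,(\sqrt n+2)H)$. Define $y_j:=I_h(\chi_jw_h)$.

Since $\D w_h=0$, we have $\D y_j=I_h(\D\chi_j\wedge w_h)$. The forms $y_j$ and $K_h\D y_j$ vanish outside $Q_j^*$. By (A1), Lemma~\ref{lem:qi}(iii) and inverse inequalities,
\begin{equation}\label{eq:yj}
\nm{y_j}+H\nm{\D y_j}\lesssim\bar w_j,\qquad\nm{K_h\D y_j}\lesssim M^{-1}\bar w_j.
\end{equation}
On each element, $y_j-\chi_j(x_T)w_h=I_T\big((\chi_j-\chi_j(x_T))w_h\big)$. This has norm $\lesssim M^{-1}\nm{w_h}_T$, and it vanishes unless $T$ meets the support of $\chi_j$. By (A2), there are $c,C\simeq1$ such that
\begin{equation}\label{eq:coercive}
(w_h,y_j)_h\ge c\,w_j^2-CM^{-1}\bar w_j^2.
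\end{equation}

\medskip\noindent\emph{(ii) Comparison with the continuous potential.}
Let $y\in X_h^k$ and $\phi:=(\Id-\Pi)y$. By \eqref{eq:homotopy},
\[
z:=y-J_h\phi-K_h\D y=J_h\Pi y+\D K_hy\in Z_h.
\]
Test \eqref{eq:problem} with $z$. We have $(g,y)=(\Pi g,y)+(g,\phi)$, and $(w_h,\phi)=0$ because $w_h\in Z$. Hence
\begin{equation}\label{eq:identity}
\begin{aligned}
(w_h,y)_h={}&(\Pi g+q,y)+(w_h,K_h\D y)_h-(g+q,K_h\D y)\\
&+(g,\phi-J_h\phi)-(q,J_h\phi)+\big[(w_h,J_h\phi)_h-(w_h,\phi)\big].
\end{aligned}
\end{equation}
On each element, the second line is unchanged if the constant $a_T$ of \eqref{eq:osc} is subtracted from both $\phi$ and $J_h\phi$. This follows from (A2) and from the zero mean of $q$. The second line is therefore bounded in absolute value by a multiple of
\[
\sum_T\big(\nm{w_h}_T+\nm g_T+\nm q_T\big)\nm{\Os\phi}_{B_T}\lesssim\sum_i(\bar w_i+\bar G_i)\nm{\Os\phi}_{Q_i}.
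\]
For the last bound, write $\nm{\Os\phi}_{B_T}\le\sum_i\nm{\Os\phi}_{B_T\cap Q_i}$ and apply the Cauchy--Schwarz inequality for each $i$. The balls $B_T$ have bounded overlap, and $T\subset\overline{Q_i^*}$ whenever $B_T$ meets $Q_i$.

Now take $y=\sum_jb_jy_j$ with $b_j\ge0$. Combining \eqref{eq:yj}, \eqref{eq:coercive} and \eqref{eq:identity}, we obtain
\begin{equation}\label{eq:master}
\sum_jb_jw_j^2\lesssim\sum_jb_j\bar w_j\big(\bar G_j+M^{-1}\bar w_j\big)+\sum_i(\bar w_i+\bar G_i)\nm{\Os(\Id-\Pi)y}_{Q_i}.
\end{equation}

\medskip\noindent\emph{(iii) Proof of the pointwise bound.}
Let $x\in Q_m$, and define
\[
\varpi_j:=(1+|j-m|)^{-\gamma},\qquad W:=\max_j\varpi_jw_j,\qquad E:=\max_j\varpi_j\bar G_j.
\]
Then $\varpi_j\le(1+|i-j|)^\gamma\varpi_i$ for all $i,j$, and hence $\varpi_j\bar w_j\lesssim W$. Choose an index $j$ at which $W$ is attained. Apply \eqref{eq:master} with $y=y_j$ and multiply by $\varpi_j^2$. Using \eqref{eq:key1} and \eqref{eq:yj}, we find
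\begin{align*}
W^2&\lesssim W(E+M^{-1}W)+(W+E)\,\varpi_j\sum_i(1+|i-j|)^\gamma\nm{\Os(\Id-\Pi)y_j}_{Q_i}\\
&\lesssim WE+M^{-s}W^2.
\end{align*}
We fix $M$ large enough to absorb the last term, which gives $W\lesssim E$.

From now on $H\simeq h$. An inverse inequality gives $|w_h(x)|\lesssim h^{-n/2}\bar w_m\lesssim h^{-n/2}E$. Moreover, since $|\Omega\cap B(x',h)|\simeq h^n$ for all $x'\in\Omega$, Fubini's theorem gives
\begin{equation}\label{eq:Gj}
\bar G_j\lesssim\nm G_{B(x_j,(c_3+1)H)}.
\end{equation}
These two bounds prove \eqref{eq:pointwise}, and therefore \eqref{eq:Lp} for $p=\infty$.

\medskip\noindent\emph{(iv) Proof of the $L^p$ bound.}
Let $2\le p<\infty$, let $p'$ be the conjugate exponent, and let $M$ be free again. Set $\hat y_j:=y_j/\bar w_j$, with $\hat y_j:=0$ if $\bar w_j=0$. Consider the linear map
\[
(\lambda_j)_j\mapsto\Big(\Os(\Id-\Pi)\sum_j\lambda_j\hat y_j\Big|_{Q_i}\Big)_i.
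\]
By \eqref{eq:key1} and \eqref{eq:yj}, it has norm $\lesssim M^{-s}$ from $\ell^1$ to $\ell^1(L^2)$. By \eqref{eq:key2} and the bounded overlap of the $Q_j^*$, the same bound holds from $\ell^2$ to $\ell^2(L^2)$. By the Riesz--Thorin theorem it holds from $\ell^{p'}$ to $\ell^{p'}(L^2)$.

Take $b_j=w_j^{p-2}$ in \eqref{eq:master}, so that $\lambda_j=b_j\bar w_j\le\bar w_j^{p-1}$. H\"older's inequality and $\nm{(\bar w_j)}_{\ell^p}\lesssim\nm{(w_j)}_{\ell^p}$ give
\[
\nm{(w_j)}_{\ell^p}^p\lesssim\nm{(w_j)}_{\ell^p}^{p-1}\Big(\nm{(\bar G_j)}_{\ell^p}+M^{-s}\nm{(w_j)}_{\ell^p}\Big).
\]
Fix $M$ large enough to absorb the last term. Inverse inequalities, \eqref{eq:Gj} and H\"older's inequality then yield
\[
\nm{w_h}_{L^p}\lesssim h^{\frac np-\frac n2}\nm{(w_j)}_{\ell^p}\lesssim h^{\frac np-\frac n2}\nm{(\bar G_j)}_{\ell^p}\lesssim\nm G_{L^p}.\qedhere
\]
\end{proof}

\section{Proof of the weak maximum principle}\label{sec:wmp}

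In this section $k=1$, the boundary conditions are essential, $Z=\nabla H_0^1(\Omega)$ and $Z_h=\nabla\mathring U_h$. We first pass from bounds on gradients to bounds on values.

\begin{lemma}[Element means of a Galerkin error]\label{lem:means}
Let $n\ge3$, $\sigma\ge0$ and $b\ge0$. Let $e\in H_0^1(\Omega)$ satisfy $(\nabla e,\nabla v)=0$ for all $v\in\mathring U_h$, and
\[
\nm{\nabla e}_T\le b\,h^{n/2-1}\Big(\frac h{h+\delta(x_T)}\Big)^\sigma\qquad\text{for all elements }T.
\]
Then the mean of $e$ on any element is, in absolute value, $\lesssim b$ if $\sigma>0$, and $\lesssim(1+|\log h|)b$ if $\sigma=0$.
\end{lemma}

\begin{proof}
Take $s=\frac14$. Decreasing a positive $\sigma$ if needed, we may assume $2\sigma<s$. Fix an element $T_0$, and let $z\in H_0^1(\Omega)$ solve $-\Delta z=\mathbf 1_{T_0}/|T_0|$. Then $\nabla z\in Y^1$. Comparison with the Newtonian potential gives $0\le z(x)\lesssim(h+|x-x_{T_0}|)^{2-n}$. Let $z_h\in\mathring U_h$ be the Scott--Zhang interpolant \cite{SZ} of $z$, and let $\omega_T$ be the patch of elements touching $T$. The mean of $e$ on $T_0$ equals $(\nabla e,\nabla(z-z_h))$.

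For $R=2^{l+4}h\lesssim1$, let $\mathcal T_l$ be the set of elements with $R/2\le|x_T-x_{T_0}|<R$, the lower bound being dropped when $l=0$. Let $\eta$ be a cut-off at scale $R$ for this annulus, or ball if $l=0$, equal to $1$ on all the patches $\omega_T$ with $T\in\mathcal T_l$. Caccioppoli's inequality and the bound on $z$ give
\[
\nm{\eta\nabla z}+R\nm{\D(\eta\nabla z)}+R\nm{\D^*(\eta\nabla z)}\lesssim R^{1-n/2}.
\]
By Lemma~\ref{lem:reg}, the function $F:=\varrho_R^{-s}|\nabla z|+\varrho_R^{1-s}|\nabla^2z|$ has $L^2$-norm $\lesssim R^{1-n/2-s}$ on the union of these patches.

We use the local $H^1$-stability of the interpolant when $\varrho(x_T)\le4h$, and its local $H^2$ error estimate otherwise. In both cases
\[
\nm{\nabla(z-z_h)}_T\lesssim h\,(h+\varrho_R(x_T))^{s-1}\nm F_{\omega_T}.
\]
By the Cauchy--Schwarz inequality,
\[
\sum_{T\in\mathcal T_l}\nm{\nabla e}_T\nm{\nabla(z-z_h)}_T\lesssim b\,h^\sigma\Big(\int_{B(x_{T_0},2R)}\delta_R^{-2\sigma}\varrho_R^{2s-2}\Big)^{1/2}R^{1-n/2-s}.
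\]
Since $2\sigma<s$, there are conjugate exponents $a,a'$ with $2\sigma a<1$ and $(2-2s)a'<2$. H\"older's inequality and \eqref{eq:volume} bound the integral by a multiple of $R^{n-2\sigma+2s-2}$. The sum over $\mathcal T_l$ is therefore $\lesssim b\,2^{-l\sigma}$. It remains to sum over $l\lesssim1+|\log h|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wmp}]
(i) Set $b:=\nm{u_h}_{L^\infty(\partial\Omega)}$. Let $\chi\in U_h$ equal $u_h$ at the boundary nodes and vanish at the other nodes. It is supported in $\{\delta\le h\}$, and $\nm\chi_{L^\infty}+h\nm{\nabla\chi}_{L^\infty}\lesssim b$. Let $u$ be the harmonic function with $u-\chi\in H_0^1(\Omega)$. Then $|u|\le b$, and
\[
\Pi\nabla\chi=\nabla(\chi-u),\qquad\Pi_h\nabla\chi=\nabla(\chi-u_h).
\]
We use the interior gradient estimate for $u$ where $\delta>2h$, and Caccioppoli's inequality for $u-\chi$ elsewhere. This gives $(\nabla u)^\sharp+(\nabla\chi)^\sharp\lesssim b/(h+\delta)$.

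Apply \eqref{eq:pointwise} with $g=\nabla\chi$ and $q=0$. Since $\gamma<1$ and $h(h+\delta(x))\le(h+|x-y|)(h+\delta(y))$, we obtain
\[
|\nabla u_h(x)|\lesssim\frac bh\Big(\frac h{h+\delta(x)}\Big)^\gamma.
\]
Lemma~\ref{lem:means} thus applies to $e=u-u_h$ with $\sigma=\gamma$. It shows that the element means of $u_h$ are $\lesssim b$ in absolute value. Since $h\nm{\nabla u_h}_{L^\infty}\lesssim b$, the claim follows.

\smallskip
(ii) As $R_h$ is a projection, it suffices to bound $\nm{R_hu}_{L^\infty}$ by a multiple of $(1+|\log h|)b$, where $b:=\nm u_{L^\infty}$. Let $m$ be the degree of $U_h$. Using bubble functions, first on the interior faces and then on the elements, construct $\tilde u\in H_0^1(\Omega)$ with the same moments as $u$ up to degree $m$ on these faces and elements, and with $\nm{\tilde u}_{L^\infty}+h\nm{\nabla\tilde u}_{L^\infty}\lesssim b$. Elementwise integration by parts gives $R_h\tilde u=R_hu$.

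By Theorem~\ref{thm:main}, $\nm{\nabla R_hu}_{L^\infty}\lesssim b/h$. Lemma~\ref{lem:means} applied to $e=\tilde u-R_hu$ with $\sigma=0$ bounds the element means of $R_hu$, and we conclude as in (i).
\end{proof}

\appendix

\section{Conforming realisation of the DDR complex}\label{app:ddr}

Conforming liftings of DDR unknowns on a simplicial submesh were introduced in \cite{DDP}; see also \cite{CR}. We give a construction of this type with the precise properties used above.

Let $f$ be a $d$-cell with $d\ge k$, and let $\kappa$ be the Koszul operator on $f$. The component $\omega_f$ of $\ul\omega$ lies in $\star^{-1}\Po_r^-\Lambda^{d-k}(f)$, and $\ul I$ matches the moments against $\Po_r^-\Lambda^{d-k}(f)$. We use the following properties of the potentials $P_f$ and of the discrete differential $\ul\D$; see \cite[Section~3]{BDDH} and \cite[Section~2.3 and Appendix~A]{DDHP}.
\begin{enumerate}[label=(D\arabic*)]
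\item $P_f\ul\omega$ and $\omega_f$ have the same moments against $\Po_r^-\Lambda^{d-k}(f)$, and they are equal if $d=k$.
\item For $d>k$ and $\nu\in\kappa\Po_r\Lambda^{d-k}(f)$, and also for $\nu=1$ when $d=k+1$,
\[
(-1)^{k+1}\int_fP_f\ul\omega\wedge\D\nu=\int_fP_f\ul\D\,\ul\omega\wedge\nu-\int_{\partial f}P_{\partial f}\ul\omega\wedge\tr\nu.
\]
\item $\ul\D\,\ul\D=0$, $\ul\D\,\ul I=\ul I\D$, and $P_f\ul Ia=a$ for $a\in\Po_r\Lambda^k(f)$. The commutation only uses Stokes' formula on the cells, so it holds for piecewise $C^1$ forms in $\Co^k$.
\item $\nm{P_f\ul\omega}_{L^2(f)}+h\tn{\ul\D\,\ul\omega}_f\lesssim\tn{\ul\omega}_f$. The second bound follows from the first and from discrete inverse and trace inequalities.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:ddr}]
Let $W^k(f)$ be the finite element space $\Po^-_{r+n+2}\Lambda^k$ on the submesh of $f$, and let $\mathring W^k(f)$ be its subspace with zero trace on $\partial f$. We construct $L_f\ul\omega\in W^k(f)$ such that
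\begin{enumerate}[label=(L\arabic*)]
\item $\tr_{f'}L_f\ul\omega=L_{f'}\ul\omega$ for the cells $f'\subset\partial f$ of dimension at least $k$;
\item $\D L_f\ul\omega=L_f\ul\D\,\ul\omega$ if $k<d$;
\item $\int_f(L_f\ul\omega-P_f\ul\omega)\wedge\mu=0$ for all $\mu\in\Po^-_{r+1}\Lambda^{d-k}(f)$.
\end{enumerate}
We proceed by increasing $d$ and, for fixed $d$, by decreasing $k$. For $k=d$, set $L_f\ul\omega:=\omega_f$. Assume now $k<d$.

\emph{(i) Trace and derivative.} The boundary datum $b:=(L_{f'}\ul\omega)_{f'\subset\partial f}$ and the form $\xi:=L_f\ul\D\,\ul\omega$ are already defined. By induction, $\D\xi=0$ and $\tr\xi=\D b$. When $k=d-1$, (D2) with $\nu=1$ gives $\int_f\xi=\int_{\partial f}b$.

Extend $b$ to $\tilde b\in W^k(f)$ by setting its interior degrees of freedom to zero. Then $\xi-\D\tilde b$ is a closed element of $\mathring W^{k+1}(f)$, with zero integral if $k+1=d$. The complex $\mathring W^\bullet(f)$ has the cohomology of the pair $(f,\partial f)$ \cite{AFW,Lic}, and $f$ is a ball. Hence there is $w\in W^k(f)$ with $\tr w=b$ and $\D w=\xi$.

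The submeshes of the cells have finitely many combinatorial types, and the spaces are invariant under piecewise affine isomorphisms. By shape regularity and scaling, we can therefore choose $w$ with
\[
\nm w_{L^2(f)}\lesssim h^{1/2}\nm b_{L^2(\partial f)}+h\nm\xi_{L^2(f)}\lesssim\tn{\ul\omega}_f,
\]
where the last bound uses the induction hypothesis and (D4).

\emph{(ii) Moments.} We have
\[
\Po^-_{r+1}\Lambda^{d-k}(f)=\D\kappa\Po_r\Lambda^{d-k}(f)\oplus\kappa\Po_r\Lambda^{d-k+1}(f).
\]
Let $\nu\in\kappa\Po_r\Lambda^{d-k}(f)$. This form and its traces are trimmed polynomials of degree $r+1$. By Stokes' formula, (L3) for $\xi$ and $b$, and (D2), the form $w$ satisfies (L3) for $\mu=\D\nu$.

The second summand is trivial if $k=0$. If $k\ge1$, let $b_S$ be the bubble function of one $d$-simplex $S$ of the submesh of $f$, extended by zero. Add $\D\eta$ to $w$, where $\eta:=b_S\star^{-1}\D\mu_0\in\mathring W^{k-1}(f)$ and $\mu_0\in\kappa\Po_r\Lambda^{d-k+1}(f)$. This preserves (L1), (L2) and the moments already matched. For $\mu\in\kappa\Po_r\Lambda^{d-k+1}(f)$,
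\[
\int_f\D\eta\wedge\mu=\pm\int_Sb_S\langle\D\mu_0,\D\mu\rangle.
\]
Since $\D$ is injective on this Koszul space, the right-hand side is a definite form, uniformly so after scaling. We can thus choose $\mu_0$ so that (L3) holds, with $\nm{\D\eta}_{L^2(f)}\lesssim\tn{\ul\omega}_f$.

\emph{(iii) Conclusion.} Define $L_f\ul\omega$ as the element of $W^k(f)$ closest to $P_f\ul\omega$ in $L^2(f)$ among those that satisfy (L1)--(L3). It depends linearly on $\ul\omega$, and $\nm{L_f\ul\omega}_{L^2(f)}\lesssim\tn{\ul\omega}_f$. If $a\in\Po_r\Lambda^k(f)$, then by induction and (D3) the form $a$ satisfies the constraints for $\ul\omega=\ul Ia$. Hence $L_f\ul Ia=a$.

By (L1) and (L2), the $L_T$ patch together into a cochain map $L$ with values in $\Co^k(\Omega)$. By (L3) and (D1), $\ul IL=\Id$. Since $\tn{\ul Iu}_T\lesssim h^{n/2}\nm u_{L^\infty(T)}$, inverse inequalities give the norm equivalence and (A1). Finally, $\star\Po_r\Lambda^k(T)\subset\Po^-_{r+1}\Lambda^{n-k}(T)$, so (L3) gives $\pi_rL\ul\omega=P_T\ul\omega$. For $a\in\Po_r\Lambda^k(T)$, the discrete product of $\ul Ia$ and $\ul\omega$ is then $(a,P_T\ul\omega)_T=(a,L\ul\omega)_T$. This is (A2).
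\end{proof}

\section{A commuting quasi-interpolator}\label{app:qi}

The construction follows the smoothed interpolators of \cite{AFW,CW,EG}. We do not need a projection, and the homotopy formula \eqref{eq:homotopy} takes its place.

\begin{proof}[Proof of Lemma~\ref{lem:qi}]
Since $\Omega$ is Lipschitz, there are a smooth compactly supported vector field $\nu$, transversal to $\partial\Omega$, and $c,t_0>0$ with the following property \cite{EG}. For $0<t\le t_0$ and $|\xi|\le1$, the map
\[
\Phi_{t,\xi}(x):=x+t(\nu(x)+c\xi)
\]
sends $\overline\Omega$ into $\Omega$ in the natural case, where $\nu$ points inwards. In the essential case, where $\nu$ points outwards, it sends $\partial\Omega$ outside $\overline\Omega$.

Let $\rho$ be a smooth probability density supported in the unit ball. For $u$ extended by zero, define $S_tu:=\int\rho(\xi)\,\Phi_{t,\xi}^*u\,\D\xi$ and
\[
(N_tu)_x(v_1,\dots,v_{k-1}):=\int\rho(\xi)\,u_{\Phi_{t,\xi}(x)}\big(\nu(x)+c\xi,\,D\Phi_{t,\xi}(x)v_1,\dots,D\Phi_{t,\xi}(x)v_{k-1}\big)\,\D\xi.
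\]
Changing the variable from $\xi$ to $\Phi_{t,\xi}(x)$ shows that both forms are smooth on $\overline\Omega$. In the essential case they vanish on $\partial\Omega$. For $u\in V^k$, naturality of $\D$, Cartan's formula and density give
\begin{equation}\label{eq:cartan}
\D S_tu=S_t\D u,\qquad\partial_tS_tu=\D N_tu+N_t\D u.
\end{equation}

Set $\tau:=\min(h,t_0)\simeq h$, and define
\[
J_h:=I_hS_\tau,\qquad K_h:=-\int_0^\tau I_hN_t\,\D t.
\]
Point (i) follows from \eqref{eq:cartan} and (A1). For $c_1$ large enough, we have $\nm{S_\tau u}_{L^\infty(T)}\lesssim h^{-n/2}\nm u_{B_T}$ and $\nm{N_tu}_{L^\infty(T)}\lesssim\nm u_{L^\infty(B_T\cap\Omega)}$ for $t\le\tau$. If $B_T\subset\Omega$ and $a$ is constant, then $S_\tau a=a+O(h)|a|$ on $T$, since $D\Phi_{\tau,\xi}=\Id+O(h)$. With (A1), these facts give Point (ii) and the bound on $K_h$.

To prove \eqref{eq:homotopy}, apply $I_h$ to the second identity in \eqref{eq:cartan} and integrate over $(t,\tau)$. It remains to show that $I_hS_tu\to I_hu$ as $t\to0$. Let $x$ lie in the relative interior of a simplex $F$ of $\mathcal S_h$. For small $t$, the form $\tr_FS_tu(x)$ is an average of values of $u$ on the $n$-simplices containing $F$. These values are taken at points tending to $x$, and on vectors tending to tangent vectors of $F$. They all converge to $\tr_Fu(x)$, because the trace is single-valued. In the essential case with $F\subset\partial\Omega$, both $\tr_FS_tu$ and $\tr_Fu$ vanish. By dominated convergence, all the moments in (A1) converge, which concludes the proof.
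\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AFW} D.~N. Arnold, R.~S. Falk, and R.~Winther. Finite element exterior calculus, homological techniques, and applications. \emph{Acta Numer.} 15 (2006).
\bibitem{BDDH} F.~Bonaldi, D.~A. Di~Pietro, J.~Droniou, and K.~Hu. An exterior calculus framework for polytopal methods. \emph{J. Eur. Math. Soc.}; arXiv:2303.11093.
\bibitem{CR} S.~H. Christiansen and F.~Rapetti. Interpretation of a discrete de Rham method as a finite element system. arXiv:2512.05912.
\bibitem{CW} S.~H. Christiansen and R.~Winther. Smoothed projections in finite element exterior calculus. \emph{Math. Comp.} 77 (2008).
\bibitem{Cos} M.~Costabel. A remark on the regularity of solutions of Maxwell's equations on Lipschitz domains. \emph{Math. Methods Appl. Sci.} 12 (1990).
\bibitem{CD} M.~Costabel and M.~Dauge. Maxwell and Lam\'e eigenvalues on polyhedra. \emph{Math. Methods Appl. Sci.} 22 (1999).
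\bibitem{DLSW} A.~Demlow, D.~Leykekhman, A.~H. Schatz, and L.~B. Wahlbin. Best approximation property in the $W^1_\infty$ norm for finite element methods on graded meshes. \emph{Math. Comp.} 81 (2012).
\bibitem{DDHP} D.~A. Di~Pietro, J.~Droniou, M.-L. Hanot, and S.~Pitassi. Uniform Poincar\'e inequalities for the discrete de Rham complex of differential forms. arXiv:2501.16116.
\bibitem{DDHP2} D.~A. Di~Pietro, J.~Droniou, M.~Hanot, and S.~Pitassi. Sobolev inequalities for the Discrete de Rham complex and an application to the Navier--Stokes equations. arXiv:2611.13164.
\bibitem{DDP} D.~A. Di~Pietro, J.~Droniou, and S.~Pitassi. Conforming lifting and adjoint consistency for the Discrete de Rham complex of differential forms. arXiv:2509.21449.
\bibitem{DRS} L.~Diening, J.~Rolfes, and A.~J. Salgado. Pointwise gradient estimate of the Ritz projection. \emph{SIAM J. Numer. Anal.} 62 (2024).
\bibitem{Dur} R.~G. Dur\'an. Error analysis in $L^p$, $1\le p\le\infty$, for mixed finite element methods for linear and quasi-linear elliptic problems. \emph{RAIRO Mod\'el. Math. Anal. Num\'er.} 22 (1988).
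\bibitem{EG} A.~Ern and J.-L. Guermond. Mollification in strongly Lipschitz domains with application to continuous and discrete de Rham complexes. \emph{Comput. Methods Appl. Math.} 16 (2016).
\bibitem{GN} L.~Gastaldi and R.~H. Nochetto. Sharp maximum norm error estimates for general mixed finite element approximations to second order elliptic equations. \emph{RAIRO Mod\'el. Math. Anal. Num\'er.} 23 (1989).
\bibitem{GT} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.
\bibitem{Gri} P.~Grisvard. \emph{Elliptic Problems in Nonsmooth Domains}. Pitman, 1985.
\bibitem{GLRS} J.~Guzm\'an, D.~Leykekhman, J.~Rossmann, and A.~H. Schatz. H\"older estimates for Green's functions on convex polyhedral domains and their applications to finite element methods. \emph{Numer. Math.} 112 (2009).
\bibitem{Hip} R.~Hiptmair. Finite elements in computational electromagnetism. \emph{Acta Numer.} 11 (2002).
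\bibitem{LL} D.~Leykekhman and B.~Li. Weak discrete maximum principle of finite element methods in convex polyhedra. \emph{Math. Comp.} 90 (2021).
\bibitem{Lic} M.~W. Licht. Complexes of discrete distributional differential forms and their homology theory. \emph{Found. Comput. Math.} 17 (2017).
\bibitem{MMT} D.~Mitrea, M.~Mitrea, and M.~Taylor. Layer potentials, the Hodge Laplacian, and global boundary problems in nonsmooth Riemannian manifolds. \emph{Mem. Amer. Math. Soc.} 150 (2001).
\bibitem{Mit} M.~Mitrea. Dirichlet integrals and Gaffney--Friedrichs inequalities in convex domains. \emph{Forum Math.} 13 (2001).
\bibitem{NS} J.~A. Nitsche and A.~H. Schatz. Interior estimates for Ritz--Galerkin methods. \emph{Math. Comp.} 28 (1974).
\bibitem{RS} R.~Rannacher and R.~Scott. Some optimal error estimates for piecewise linear finite element approximations. \emph{Math. Comp.} 38 (1982).
\bibitem{Sch80} A.~H. Schatz. A weak discrete maximum principle and stability of the finite element method in $L_\infty$ on plane polygonal domains.~I. \emph{Math. Comp.} 34 (1980).
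\bibitem{Sch98} A.~H. Schatz. Pointwise error estimates and asymptotic error expansion inequalities for the finite element method on irregular grids.~I. Global estimates. \emph{Math. Comp.} 67 (1998).
\bibitem{SW} A.~H. Schatz and L.~B. Wahlbin. Interior maximum norm estimates for finite element methods. \emph{Math. Comp.} 31 (1977).
\bibitem{SZ} L.~R. Scott and S.~Zhang. Finite element interpolation of nonsmooth functions satisfying boundary conditions. \emph{Math. Comp.} 54 (1990).
\end{thebibliography}

\end{document}
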